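\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fine}{\hfill \framebox(7,7){}\bigskip}

\begin{document}

\title{Multidegrees of the syzygies of Veronese embeddings of projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

{\small {\bf Abstract.}
Let $d\geq 2$ be fixed. We determine, to leading order as $n\to\infty$, the multidegrees that occur in every row of the Betti table of the $d$-th Veronese embedding of ${\bf P}^{n-1}_{\bf C}$. This proves an asymptotic form of the dominant weights conjecture of Bruce, Erman, Goldstein and Yang. We also prove that, for $d\geq3$, the Young diagrams at the beginning of the $q$-th row become rectangular as $q\to\infty$, uniformly in $n$.}

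\bigskip

\section{Introduction}

Let $S={\bf C}[x_1,\dots,x_n]$ and $d\geq2$. We denote by $K_p(m)$ the homology of
$$\wedge^{p+1}S_d\otimes S_{m-d}\longrightarrow\wedge^{p}S_d\otimes S_{m}\longrightarrow\wedge^{p-1}S_d\otimes S_{m+d},$$
and we set $K(m)=\oplus_pK_p(m)$. Then $K_p(qd)$ is the space of minimal $p$-th syzygies of degree $p+q$ of the $d$-th Veronese embedding of ${\bf P}^{n-1}$, and $K(qd)$ is the $q$-th row of its Betti table. (Thus ${\cal O}(d)$ satisfies Property $N_p$ iff $K_i(qd)=0$ for $i\leq p$ and $q\geq2$. The other values of $m$ give the syzygies of the modules $\oplus_qS_{qd+k}$.)

The group $GL_n$ acts on $K_p(m)$. Its weights $b\in{\bf N}^n$ are the multidegrees of the syzygies, and they satisfy $|b|:=\sum b_i=dp+m$. Let $A=\{a\in{\bf N}^n:|a|=d\}$. The weight space $K_p(m)_b$ is the reduced homology group $\tilde H_{p-1}(\Delta_b,{\bf C})$ of the simplicial complex
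$$\Delta_b=\Big\{F\subset A:\ b-\sum_{a\in F}a\in{\bf N}^n\Big\},$$
see \cite[Ch.~12]{St}. Rubei \cite{Ru} used the analogous complexes to settle Property $N_p$ for Segre embeddings, and compared her difficulties with those of the Veronese problem. Here we ask for which $b$ and $p$ the group $K_p(m)_b$ is nonzero, along the whole resolution.

For Property $N_p$ we refer to \cite{Gr}, \cite{OP}, \cite{BCR}, \cite{Vu}. The results on the whole resolution that are closest to ours are the following.

\smallskip

{\it Case $d=2$:}

\begin{theorem} ({\bf J\'ozefiak-Pragacz-Weyman, Reiner-Roberts}) \cite{JPW}, \cite{RR}.
If $d=2$, then $K_p(m)$ is the sum of the Schur modules $S_\lambda{\bf C}^n$, where $\lambda$ runs over the self-conjugate partitions of $2p+m$ with $m$ diagonal boxes.
\end{theorem}

{\it Case $n$ fixed and $d$ large:}

\begin{theorem} ({\bf Park}) \cite{Pa}.
If $2\leq q\leq n$ and $p\leq d^{q-1}/(n-1)!$, then $K_p(qd)=0$.
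\end{theorem}

Weights and Schur modules for growing $d$ are studied in \cite{Zh} and \cite{FZ}.

\smallskip

{\it Case $n$ and $d$ arbitrary:}

\begin{theorem}\label{EEL} ({\bf Ein-Erman-Lazarsfeld}) \cite[\S2]{EEL}.
Let $u\in\{0,\dots,d-1\}^n$ and $m=|u|$. Let $F\subset A$ be a set of $p$ vectors whose entries are smaller than $d$. Suppose that $F$ contains every $a\in A$ with $u-a\in{\bf N}^n$, and that for every $a\in F$ some entry of $u+a$ is at least $d$. Then $u+\sum_{a\in F}a$ is a weight of $K_p(m)$.
\end{theorem}

We call these the {\em monomial weights} of $K(m)$. Extending a conjecture of \cite{EL}, the authors of \cite{EEL} conjectured that $K_p(m)$ vanishes unless this construction applies. Bruce, Erman, Goldstein and Yang \cite{BEGY} proposed the finer conjecture that the maximal weights of $K_p(m)$, for the dominance order, are those of the monomial syzygies. For fixed $d\geq3$ and unbounded $n$, the earlier vanishing theorems that we know (\cite{Gr}, \cite{At}, \cite{ACI}, \cite{Ra}) reach only values of $p$ that are linear in $m$. The resolution has length about $n^d/d!$, while $m\leq n(d-1)$.

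To state our results we need some notation. Throughout the paper
$$r=\lfloor m/(d-1)\rfloor .$$
Let $A_r$ be the set of the $a\in A$ supported on $\{1,\dots,r\}$, and let $B_r$ be the set of the $a\in A$ whose support meets both $\{1,\dots,r\}$ and its complement. Write $t_\pm=\max(\pm t,0)$ and
$${\cal W}=\{\omega\in{\bf R}^n:1\geq\omega_1\geq\dots\geq\omega_n\geq-1\},\qquad
h_r(\omega)=\sum_{a\in A_r}\omega\cdot a+\sum_{a\in B_r}(\omega\cdot a)_+ .$$
By symmetry it is enough to consider the weights that are partitions, $b_1\geq\dots\geq b_n$. We measure their distance by $\mathrm{dist}(b,b')=\max_j|\sum_{i\leq j}(b_i-b'_i)|$. Our main result is

\begin{theorem}\label{main}
Let $d\geq2$ and $\eta>0$. The following holds for all $n\geq n_0(d,\eta)$, all $0\leq m\leq n(d-1)$ and all partitions $b\in{\bf N}^n$.

a) If $b$ is a weight of $K(m)$, then
$$\omega\cdot b\leq h_r(\omega)+\eta n^d\qquad\forall\,\omega\in{\cal W}.$$

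b) Conversely, if $b$ satisfies these inequalities, then there is a weight $b'$ of $K(m)$, dominated by a monomial weight, with $\mathrm{dist}(b,b')\leq2\eta n^d$.
\end{theorem}

So the conjecture of \cite{BEGY} is true up to an error $o(n^d)$, in every row. Taking $\omega=\pm(1,\dots,1)$ and using Theorem \ref{EEL}, we get in particular the shape of the ordinary Betti table.

\begin{corollary}
Let $n\to\infty$ with $m/(n(d-1))\to\tau\in(0,1)$ and $d!\,p/n^d\to\xi$. Then eventually $K_p(m)\neq0$ if $\tau^d<\xi<1-(1-\tau)^d$, and $K_p(m)=0$ if $\xi<\tau^d$ or $\xi>1-(1-\tau)^d$.
\end{corollary}

The other vectors $\omega$ give conditions that are not visible in that table. For instance, whatever $p$ is, every Young diagram in $K_p(m)$ has at least $(r-j)r^{d-1}/(d-1)!-o(n^d)$ boxes below its $j$-th row, for each $j\leq r$.

Theorem \ref{main} says nothing about Young diagrams that are low in the dominance order. Near the beginning of a row we can exclude them, with no restriction on $n$.

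\begin{theorem}\label{rigid}
Let $d\geq3$ and $\eta>0$. There is $\delta=\delta(d,\eta)>0$ such that the following holds for all $n$ and all $m\geq1/\delta$.

a) If $p\leq(1-\eta)r^d/d!$, then $K_p(m)=0$.

b) If $p\leq(1+\delta)r^d/d!$ and $S_\lambda{\bf C}^n$ occurs in $K_p(m)$, then $\lambda$ differs in at most $\eta r^d$ boxes from the rectangle with $r$ rows of length $\lfloor r^{d-1}/(d-1)!\rfloor$.
\end{theorem}

To leading order this rectangle is the diagram of $\det Sym^d{\bf C}^r$, which comes from a linear subspace ${\bf P}^{r-1}$. Both theorems are asymptotic: we do not prove the exact conjectures of \cite{EL}, \cite{EEL}, \cite{BEGY}.

The proofs use the Laplacian of a Koszul complex, a method that goes back to Kostant \cite{Ko}. For $d=2$ this Laplacian can be diagonalized, see \cite{DW}. For $d\geq3$ we first replace $S$ by a larger polynomial ring, on which the Laplacian is a sum of squares minus a diagonal operator. Then we choose the inner product by a fixed point argument. The commutation formula of Lemma \ref{squares} is the usual one for vertex operators, and the fixed point argument is modelled on the existence of equilibrium prices, as in \cite{Ga}.

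\section{A preliminary proposition}

Let $P$ be a complex polynomial ring whose variables have nonzero degrees in ${\bf N}^n$. We give $P$ the Fock inner product: the monomials are orthogonal, and the adjoint of the multiplication by a variable is the derivative with respect to it. We write $g^*$ for the adjoint of the multiplication by $g\in P$.

Let $(g_\alpha)_{\alpha\in I}$ be a finite family of multihomogeneous elements of $P$. Its Koszul complex is $\K=P\otimes\wedge{\bf C}^I$, with differential $Q=\sum g_\alpha\iota_\alpha$, where $\iota_\alpha$ is the contraction with the $\alpha$-th vector of an orthonormal basis. Let $N_\alpha$ be the projection $\iota_\alpha^*\iota_\alpha$. Since $\iota_\beta\iota_\alpha^*+\iota_\alpha^*\iota_\beta=\delta_{\alpha\beta}$, for any $Q'=\sum g'_\alpha\iota_\alpha$ we have
\begin{equation}\label{lap}
Q'^*Q+QQ'^*=\sum_\alpha g_\alpha g_\alpha'^*+\sum_{\alpha,\beta}[g_\alpha'^*,g_\beta]\,\iota_\alpha^*\iota_\beta .
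\end{equation}
Let $\K_{p,b}$ be the part of $\K$ of homological degree $p$ and multidegree $b$. It has finite dimension. A {\em state} on $\K_{p,b}$ is a convex combination $\E$ of functionals $X\mapsto\langle X\psi,\psi\rangle$ on $End(\K_{p,b})$, with $\|\psi\|=1$. The states form a compact set.

\begin{proposition}\label{fixed}
Suppose that there are real numbers $c_\alpha$ such that
$$\sum_{\alpha,\beta}\langle[g_\alpha^*,g_\beta]\varphi_\beta,\varphi_\alpha\rangle\geq-\sum_\alpha c_\alpha\|\varphi_\alpha\|^2\qquad\forall\,(\varphi_\alpha)\in P^I .$$
If $H_p(\K)_b\neq0$, then there is a state $\E$ on $\K_{p,b}$ with
$$\E(g_\alpha g_\alpha^*)\leq c_\alpha\E(N_\alpha)\qquad\forall\,\alpha\in I.$$
\end{proposition}

{\em Proof.} Let $w=(w_\alpha)$ with $w_\alpha>0$ and $\sum w_\alpha=1$. The differential $Q_w=\sum\sqrt{w_\alpha}\,g_\alpha\iota_\alpha$ is conjugate to $Q$. So the kernel of $Q_w^*Q_w+Q_wQ_w^*$ on $\K_{p,b}$ has a positive dimension that does not depend on $w$, and hence it varies continuously with $w$. Let $\E_w$ be the average of $\langle X\psi,\psi\rangle$ over an orthonormal basis of this kernel. The functions
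$$z_\alpha(w)=\E_w(g_\alpha g_\alpha^*-c_\alpha N_\alpha)$$
are continuous and bounded, say $|z_\alpha|\leq Z$. We apply (\ref{lap}) to $Q_w$, and the hypothesis to the components of $\varphi_\alpha=\sqrt{w_\alpha}\,\iota_\alpha\psi$. This gives $\sum w_\alpha z_\alpha(w)\leq0$.

For $t>0$ the map $w\mapsto(e^{tz_\alpha(w)}/\sum_\beta e^{tz_\beta(w)})_\alpha$ sends the compact convex set $\{w:w_\alpha\geq e^{-2tZ}/|I|\ \forall\alpha\}$ to itself. By Brouwer's theorem it has a fixed point $w$, at which
$$0\geq t\sum w_\alpha z_\alpha=\log\sum e^{tz_\alpha}+\sum w_\alpha\log w_\alpha\geq t\max_\alpha z_\alpha-\log|I| .$$
Any limit point of these states $\E_w$, as $t\to\infty$, has the required property.
\fine

\section{Recalls on the weights of Veronese syzygies}

The elements $x_1^d,\dots,x_n^d$ form a regular sequence. Therefore $K_p(m)$, with its multigrading, can also be computed with $\bar S=S/(x_1^d,\dots,x_n^d)$ in place of $S$, see \cite[\S2]{EEL}. The ring $\bar S$ is Gorenstein, with socle spanned by $(x_1\cdots x_n)^{d-1}$. Thus $K(m)=0$ for $m>n(d-1)$, and the self-duality of the complex $\wedge\bar S_d\otimes\bar S$ gives
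\begin{equation}\label{dual}
b\mbox{ is a weight of }K(m)\iff\sum_{a\in A}a-(1,\dots,1)-b\mbox{ is a weight of }K(n(d-1)-m).
\end{equation}
We also recall that a partition dominated by a weight of a representation of $GL_n$ is again a weight. For this fact, and for the rules of Pieri and Littlewood-Richardson, see \cite{FH}. These rules have the following consequence.

\begin{lemma}\label{columns}
Suppose that $S_\lambda{\bf C}^n$ occurs in $K_p(m)$ and that the first $j$ columns of $\lambda$ contain $w$ boxes. Then $K_{p'}(m')\neq0$ for some $m'\geq m-j$ and $p'\leq p-(w-j)/d$.
\end{lemma}

{\em Proof.} Write $\lambda=\lambda'+\lambda''$, where $\lambda''$ consists of the first $j$ columns. Since $K_p(m)$ is a polynomial functor of $S_1$, its value on a sum $U\oplus U'$ of two copies of ${\bf C}^n$ contains $S_{\lambda'}U\otimes S_{\lambda''}U'$. Write $Sym^d(U\oplus U')=Sym^dU\oplus V$ and filter the Koszul complex by the number $e$ of wedge factors in $V$. We find that $S_{\lambda''}U'$ occurs in
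$$K_{p-e}(m-s)(U)\otimes\wedge^eV\otimes Sym^sU'$$
for some $e$ and $s$. Pieri's rule gives $s\leq j$, and the degree in $U'$ gives $w\leq de+s$.
\fine

\section{Proof of Theorem \ref{main}}

\begin{notation}
$\bullet$ $\varepsilon\in(0,1/2]$ is a small parameter, and $C$ denotes positive constants that depend only on $d$.

$\bullet$ In this section $o(\cdot)$ refers to $n\to\infty$ with $d$ and $\varepsilon$ fixed. It is uniform in all the other data.

$\bullet$ $e_1,\dots,e_n$ is the standard basis of ${\bf Z}^n$. We regard a function $\phi$ on $A$ also as a symmetric function on $\{1,\dots,n\}^d$, by $\phi(i_1,\dots,i_d)=\phi(e_{i_1}+\dots+e_{i_d})$. We call it monotone if it is nondecreasing in each index.
\end{notation}

The main point is the next proposition. Roughly, it says that a weight of $K(m)$ is the degree sequence of a weighted hypergraph that can be shifted onto one containing the complete hypergraph on $r$ vertices.

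\begin{proposition}\label{clique}
Let $n$ be large with respect to $d$ and $\varepsilon$, and let $b$ be a weight of $K(m)$. Then there are $\nu_a\in[0,1]$, for $a\in A$, such that $\|b-\sum\nu_aa\|_1\leq\varepsilon n^d$ and
$$\sum_{a\in A}\nu_a\phi(a)\geq\sum_{a\in A_r}\phi(a)-C\varepsilon n^d$$
for every monotone $\phi:A\to[0,1]$.
\end{proposition}

We first deduce the theorem from it.

\bigskip

{\it Proof of Thm. \ref{main}.} a) Let $\omega\in{\cal W}$. The function $\phi(a)=(\omega\cdot a)_-/d$ is monotone, so Prop. \ref{clique} gives
$$\omega\cdot b\leq\sum_{a\in A}(\omega\cdot a)_+-L_1+C\varepsilon n^d,\qquad L_1=\sum_{a\in A_r}(\omega\cdot a)_- .$$
Apply this inequality to the dual weight in (\ref{dual}) and to $-\omega$, with the variables in the reverse order. The number $r$ is then replaced by $n-r$ or $n-r-1$, and we get
$$\omega\cdot b\leq\sum_{a\in A}(\omega\cdot a)_+-L_2+C\varepsilon n^d,\qquad L_2=\sum_{a\notin A_r\cup B_r}(\omega\cdot a)_+ .$$
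We have $h_r(\omega)=\sum_{a\in A}(\omega\cdot a)_+-L_1-L_2$. Since $\omega$ is nonincreasing, either $L_1=0$ or $L_2=0$. This proves a), on choosing $C\varepsilon\leq\eta$.

b) The function $h_r$ is the support function of the polytope
$$Z_r=\Big\{\sum_{a\in A_r}a+\sum_{a\in B_r}t_aa:\ 0\leq t_a\leq1\Big\}.$$
By the minimax theorem there is $z\in Z_r$ with $\omega\cdot(b-z)\leq\eta n^d$ for all $\omega\in{\cal W}$. Taking a vertex of the polytope of the $(t_a)$ that represent $z$, we may suppose that at most $n$ of the $t_a$ are not integers.

Let $u=(d-1)(e_1+\dots+e_r)+(m-r(d-1))e_{r+1}$. Let $F$ consist of the $a\in A$ with $u-a\in{\bf N}^n$ and of the $a\in B_r$ with $t_a=1$. The support of each $a\in F$ meets $\{1,\dots,r\}$, so Theorem \ref{EEL} applies. The resulting monomial weight differs from $z$ by at most $Cn^{d-1}$ in the norm $\|\cdot\|_1$. Let $c$ be its decreasing rearrangement.

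Write $s_j$ for the sum of the first $j$ entries of a vector. Taking $\omega=(1,\dots,1,0,\dots,0)$ and $\omega=(-1,\dots,-1)$, we find an integer $0\leq\kappa\leq2\eta n^d$ with $s_j(b)\leq s_j(c)+\kappa$ for all $j$ and $|c|\leq|b|+\kappa$. The sequence $\min(s_j(b)+\kappa,s_j(c))$, for $0\leq j\leq n$, is concave and nondecreasing, and it goes from $0$ to $|c|$. So it equals $s_j(b')$ for a partition $b'$ dominated by $c$. Then $b'$ is a weight of $K(m)$ and $\mathrm{dist}(b,b')\leq\kappa$.
\fine

To prove Prop. \ref{clique} we construct a Koszul complex to which Prop. \ref{fixed} applies.

\begin{notation}\label{ring}
Let $D=d-\varepsilon$ and $\mu_1=\rho_1=1$. For $2\leq j\leq d$ define inductively
$$\pi_j=\sum_{i=1}^{j-1}\binom{j-1}{i-1}\mu_i\rho_{j-i},\qquad\mbox{and, if }j<d,\qquad\mu_j=\frac{D\pi_j}{D-j},\quad\rho_j=\mu_j-\pi_j=\frac{j\mu_j}{D}.$$
Let $\beta=\pi_d$ and $G=\{\gamma\in{\bf N}^n:2\leq|\gamma|\leq d-1\}$. Let $P=S[y_\gamma:\gamma\in G]$, where $y_\gamma$ has multidegree $\gamma$, and write $y_{e_i}=x_i$. Define $f_\alpha\in P$, for $\alpha\in{\bf N}^n$, by
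$$\exp\Big(\sum_{1\leq|\gamma|<d}\sqrt{\mu_{|\gamma|}}\;y_\gamma\frac{z^\gamma}{\sqrt{\gamma!}}\Big)=\sum_\alpha f_\alpha\frac{z^\alpha}{\sqrt{\alpha!}} .$$
From now on $\K$ is the Koszul complex of $P$ on the elements $g_a=f_a$, for $a\in A$, and $g_\gamma=y_\gamma$, for $\gamma\in G$. We set
$$u_i=x_ix_i^*,\qquad M=\sum_iu_i,\qquad H=\sum_{\gamma\in G}|\gamma|\,y_\gamma y_\gamma^* .$$
\end{notation}

The $y_\gamma$, for $\gamma\in G$, form a regular sequence with quotient $S$, and $f_a$ is congruent to $x^a/\sqrt{a!}$ modulo them. Thus $H_p(\K)_b=K_p(m)_b$, where $m=|b|-dp$. Counting degrees on $\K_{p,b}$ we get
\begin{equation}\label{degree}
M+H=m+\sum_{\gamma\in G}(d-|\gamma|)N_\gamma .
\end{equation}
The numbers $\mu_j$, $\rho_j$ and $\beta$ are rational functions of $\varepsilon$, positive and without poles on $[0,1/2]$.

\begin{lemma}\label{squares}
We have $|\beta-(d-1)^d|\leq C\varepsilon$. Moreover, let $(\varphi_\alpha)\in P^{A\cup G}$ and
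$$\theta_\gamma=\frac1{\sqrt{\mu_{|\gamma|}}}\sum_{a\in A}\frac{\partial f_a}{\partial y_\gamma}\varphi_a,\qquad
\Theta=\sum_{i=1}^n\|\theta_{e_i}\|^2+\sum_{\gamma\in G}\rho_{|\gamma|}\Big\|\theta_\gamma+\frac{\sqrt{\mu_{|\gamma|}}}{\rho_{|\gamma|}}\varphi_\gamma\Big\|^2 .$$
Then
$$\sum_{\alpha,\alpha'}\langle[g_\alpha^*,g_{\alpha'}]\varphi_{\alpha'},\varphi_\alpha\rangle=\Theta-\beta\sum_{a\in A}\|\varphi_a\|^2-\sum_{\gamma\in G}\frac{D-|\gamma|}{|\gamma|}\|\varphi_\gamma\|^2 .$$
\end{lemma}

{\em Proof.} Let $\Phi(t)=\sum_{j=1}^{d-1}\mu_jt^j/j!$. Comparing coefficients in $(1-e^{-\Phi})'=\Phi'e^{-\Phi}$, we obtain
$$1-e^{-\Phi(t)}\equiv\sum_{j=1}^{d-1}\rho_j\frac{t^j}{j!}-\beta\frac{t^d}{d!}\pmod{t^{d+1}}.$$
For $\varepsilon=0$ the right side is $(1-1/d)t+t\Phi'/d-\beta t^d/d!$. Multiplying by $e^\Phi=\sum k_jt^j$ gives $k_j=(d-1)k_{j-1}/(d-j)$ for $1\leq j<d$, and $\beta/d!=(1-1/d)k_{d-1}$. So $\beta=(d-1)^d$ for $\varepsilon=0$, and the first assertion follows.

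Let $e^{Y(z)}$ be the series in Notation \ref{ring}, and let $v$ be a second set of formal variables. The commutator $[Y^*(v),Y(z)]$ is the scalar $\Phi(v\cdot z)$. Therefore
$$[e^{Y^*(v)},e^{Y(z)}]=(1-e^{-\Phi(v\cdot z)})\,e^{Y^*(v)}e^{Y(z)} .$$
Define $f_{\alpha,\gamma}$ by $e^{Y(z)}z^\gamma/\sqrt{\gamma!}=\sum_\alpha f_{\alpha,\gamma}z^\alpha/\sqrt{\alpha!}$, so that $\partial f_a/\partial y_\gamma=\sqrt{\mu_{|\gamma|}}f_{a,\gamma}$. Since $(v\cdot z)^j/j!=\sum_{|\gamma|=j}v^\gamma z^\gamma/\gamma!$, for $a,a'\in A$ we get
$$[f_a^*,f_{a'}]=\sum_{1\leq|\gamma|<d}\rho_{|\gamma|}f_{a,\gamma}^*f_{a',\gamma}-\beta\,\delta_{aa'} .$$
Also $[y_\gamma^*,f_a]=\partial f_a/\partial y_\gamma$ and $[y_\gamma^*,y_{\gamma'}]=\delta_{\gamma\gamma'}$. Hence the sum in the statement equals
$$\sum_i\|\theta_{e_i}\|^2+\sum_{\gamma\in G}\Big(\rho_{|\gamma|}\|\theta_\gamma\|^2+2\sqrt{\mu_{|\gamma|}}\,\mathrm{Re}\langle\theta_\gamma,\varphi_\gamma\rangle+\|\varphi_\gamma\|^2\Big)-\beta\sum_a\|\varphi_a\|^2 .$$
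We conclude by completing the squares, because $\mu_j/\rho_j-1=(D-j)/j$ for $2\leq j<d$.
\fine

The operators $u_i$ and $H$ are diagonal in the monomial basis, so a state turns them into random variables. The next lemma compares $f_af_a^*$ with $\binom ua=\prod_i\binom{u_i}{a_i}$.

\begin{lemma}\label{moments}
Let $\E$ be a state on $\K_{p,b}$, and put $\sigma_a=\E(f_af_a^*)$ and $\sigma=\sum_{a\in A}\sigma_a$. Let $T\geq2d$, let $\chi$ be the indicator of the event $\{M\leq T,\ H\leq T^2\}$, and let $\zeta=T^{d-2}\E(H)$. Then

a) $\sum_{a\in A}\big(\E(\chi\binom ua)-\sigma_a\big)_+\leq C(\zeta+\sqrt{\zeta\sigma})$;

b) $\mathrm{Prob}(T<M\leq2T)\leq C(\sigma T^{-d}+\E(H)T^{-2})$;

c) $\E(M)-\E(\chi M)\leq C(\sigma T^{1-d}+\E(H)T^{-1})$.
\end{lemma}

{\em Proof.} Write $f_a=x^a/\sqrt{a!}+R_a$. Then $R_a$ is a combination, with coefficients bounded by $C$, of at most $C$ monomials $y_{\gamma_1}\cdots y_{\gamma_k}$ with $\sum\gamma_i=a$ and $|\gamma_1|\geq2$. Let $\chi'$ be the orthogonal projection onto the span of the monomials with $M\leq T-d$ and $H\leq T^2$. For any $\psi$ we have
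$$\sum_a\|\chi'R_a^*\psi\|^2\leq C\sum\|\chi'y_{\gamma_1}^*\cdots y_{\gamma_k}^*\psi\|^2\leq CT^{d-2}\langle H\psi,\psi\rangle .$$
Indeed the middle form is diagonal in the monomial basis, and it is supported where $M\leq T$ and $H\leq T^2+d$. There the sum over $\gamma_1$ contributes a factor at most $H$, and the sum over any other $\gamma_i$ of given size contributes at most $CT^{|\gamma_i|}$.

Since $\|\chi'(x^a)^*\psi\|^2/a!=\langle\chi\binom ua\psi,\psi\rangle$, the triangle inequality gives $\E(\chi\binom ua)^{1/2}\leq\sigma_a^{1/2}+\zeta_a^{1/2}$, with $\sum\zeta_a\leq C\zeta$. Now a) follows from the Cauchy-Schwarz inequality.

Summing over $a$ we get $\E(\chi\binom Md)\leq C(\sigma+\zeta)$. This inequality for $2T$, together with Markov's inequality for $H$, proves b). To get c), sum b) over $T,2T,4T,\dots$, and note that the event $\{M\leq T,\ H>T^2\}$ contributes at most $\E(H)/T$.
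\fine

The last lemma is elementary. It will allow us to use bounds that hold only on average.

\begin{lemma}\label{maxmin}
Let $\phi:\{1,\dots,k\}^d\to{\bf R}$ be symmetric and nondecreasing in each index. Put $l(s)=\sum_y\phi(s,y)$, where $y$ runs over $\{1,\dots,k\}^{d-1}$. Then for all $v_1,\dots,v_k\geq0$
$$\sum_{s_1,\dots,s_d}\phi(s_1,\dots,s_d)v_{s_1}\cdots v_{s_d}+\sum_{s<k}(l(k)-l(s))v_s^d\ \geq\ k\,l(k)\Big(\frac{v_1+\dots+v_k}k\Big)^d .$$
\end{lemma}

{\em Proof.} By continuity we may suppose that $\phi$ is strictly increasing. Both sides are homogeneous of degree $d$, and they agree at $(1,\dots,1)$. So it is enough to show that a minimum point $v$ of the left side on the simplex $\sum v_s=k$ is constant.

Let $p_s$ be the $s$-th partial derivative of the left side at $v$. If $v_s>0$, then $p_s=\min_tp_t$. Moreover
$$p_s-p_k=d\sum_y\big(\phi(k,y)-\phi(s,y)\big)\big(v_s^{d-1}-v_{y_1}\cdots v_{y_{d-1}}\big).$$
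Suppose that $v$ is not constant. If it attained its maximum at some $s<k$, we would have $v_s>0$ and $p_s>p_k$, which is impossible. So the maximum is attained at $k$, and $p_k=\min_tp_t$. But $v$ attains its minimum at some $s<k$, and there $p_s<p_k$, a contradiction.
\fine

{\it Proof of Prop. \ref{clique}.} By Prop. \ref{fixed} and Lemma \ref{squares} there is a state $\E$ on $\K_{p,b}$ such that, with $\nu_\alpha=\E(N_\alpha)\in[0,1]$,
$$\sigma_a\leq\beta\nu_a\quad(a\in A),\qquad|\gamma|\,\E(y_\gamma y_\gamma^*)\leq(d-\varepsilon-|\gamma|)\nu_\gamma\quad(\gamma\in G).$$
The first inequalities give $\sigma\leq Cn^d$. Summing the second ones and using (\ref{degree}), we get
$$\E(M)\geq m+\varepsilon\sum_{\gamma\in G}\nu_\gamma,\qquad\E(H)\leq d\sum_{\gamma\in G}\nu_\gamma\leq\frac d\varepsilon\,\E(M).$$
We apply Lemma \ref{moments} with $T=n/\varepsilon$. Part c) gives $\E(M)-\E(\chi M)\leq C(\varepsilon n+\E(M)/n)$. For large $n$ it follows that
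$$\E(M)\leq Cn/\varepsilon,\qquad\E(H)+\sum_{\gamma\in G}\nu_\gamma\leq Cn/\varepsilon^2,\qquad\E(\chi M)\geq m-C\varepsilon n .$$
The vector $b-\sum_{a\in A}\nu_aa$ has nonnegative entries, whose sum is $\E(M+H)+\sum_G|\gamma|\nu_\gamma=o(n^d)$. This proves the first assertion.

By Lemma \ref{moments} a) we have $\sum_a(\E(\chi\binom ua)-\beta\nu_a)_+=o(n^d)$. The nonnegative numbers $u^a/a!-\binom ua$ have sum $M^d/d!-\binom Md\leq CM^{d-1}$. Hence, for every function $\phi':A\to[0,1]$,
\begin{equation}\label{key}
\E\Big(\chi\sum_{i_1,\dots,i_d}\phi'(i_1,\dots,i_d)u_{i_1}\cdots u_{i_d}\Big)\leq d!\,\beta\sum_{a\in A}\nu_a\phi'(a)+o(n^d).
\end{equation}

Let $\ell=\lceil\varepsilon n\rceil$ and $k=\lfloor r/\ell\rfloor$. If $k<2$, then $|A_r|\leq C\varepsilon n^d$ and there is nothing more to prove. Otherwise divide $\{1,\dots,n\}$ into consecutive intervals $I_1,\dots,I_k$, the first $k-1$ of which have length $\ell$. Set
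$$v_s=\frac{\chi}{\beta^{1/d}\ell}\sum_{i\in I_s}u_i,\qquad\bar\phi(s_1,\dots,s_d)=\phi(\min I_{s_1},\dots,\min I_{s_d}).$$
For $s<k$, inequality (\ref{key}) for the indicator of $I_s^d$ gives $\E(v_s^d)\leq1+o(1)$, because $\nu_a\leq1$. The bounds on $\E(\chi M)$ and on $\beta$ give $\E(\sum v_s)\geq k-C$.

Now apply Lemma \ref{maxmin} to $\bar\phi$ and take expectations. By Jensen's inequality, and since $0\leq l(s)\leq k^{d-1}$, we get
$$\E\Big(\sum\bar\phi(s_1,\dots,s_d)v_{s_1}\cdots v_{s_d}\Big)\geq k\,l(k)-\sum_s(l(k)-l(s))-Ck^{d-1}=\sum\bar\phi-Ck^{d-1}.$$
We multiply by $\ell^d$. By (\ref{key}) and the monotonicity of $\phi$, the left side becomes at most $d!\sum\nu_a\phi(a)+o(n^d)$. On the right side $\ell^dk^{d-1}\leq C\varepsilon n^d$. Finally, if all $s_j<k$, then $\phi\leq\bar\phi(s_1+1,\dots,s_d+1)$ on $I_{s_1}\times\dots\times I_{s_d}$. Since $(k-1)\ell>r-2\ell$, this implies
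$$\ell^d\sum\bar\phi\ \geq\sum_{i_1,\dots,i_d\leq(k-1)\ell}\phi(i_1,\dots,i_d)\ \geq\ d!\sum_{a\in A_r}\phi(a)-C\varepsilon n^d .$$
The second assertion follows.
\fine

\section{Proof of Theorem \ref{rigid}}

In this section $d\geq3$, the number $n$ is arbitrary, and $m$ is large with respect to $d$ and $\varepsilon$. We suppose that $S_\lambda{\bf C}^n$ occurs in $K_p(m)$ and that $p\leq(1+\varepsilon)r^d/d!$. We need to keep the action of $GL_n$, so we fix the inner product instead of using Prop. \ref{fixed}.

\begin{notation}
Let $\Gamma=m^{d-1}/(d-1)!$. We give $\K$ the rescaled differential
$$Q=\sum_{a\in A}f_a\iota_a+\sum_{\gamma\in G}\sqrt{|\gamma|\Gamma}\;y_\gamma\iota_\gamma .$$
We let $GL_n$ act on the variables $y_\alpha$, and on the exterior generators, as it acts on the monomials $x^\alpha/\sqrt{\alpha!}$. Then $Q$ is equivariant and the inner product is $U(n)$-invariant. So we can fix a highest weight vector $\psi\in\K_{p,\lambda}$ with $\|\psi\|=1$ and $Q\psi=Q^*\psi=0$.

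Let $\E(X)=\langle X\psi,\psi\rangle$, $\nu_\alpha=\E(N_\alpha)$ and $\bar u_i=\E(u_i)$. Let $\theta_\gamma$ and $\Theta$ be as in Lemma \ref{squares}, for $\varphi_a=\iota_a\psi$ and $\varphi_\gamma=\sqrt{|\gamma|\Gamma}\,\iota_\gamma\psi$. Let $n_1=\min(n,\lceil\varepsilon^{-1/2}m^{d-1}\rceil)$.
\end{notation}

The proof rests on the following two propositions.

\begin{proposition}\label{energy}
We have $p\geq(1-C\varepsilon)r^d/d!$. Moreover
$$\Theta\leq C\varepsilon m^d,\qquad\sigma\leq Cm^d,\qquad\E(M)\leq(1+C\sqrt\varepsilon)m,$$
$$\E(H)+\sum_{\gamma\in G}\nu_\gamma\leq Cm,\qquad\E(M(M+H))\leq Cm^{d-1/4}.$$
\end{proposition}

\begin{proposition}\label{rows}
We have $\sum_{i\leq n_1}\lambda_i\big(1-\frac{\bar u_i}{d-1}\big)_+\leq C\varepsilon^{1/4}m^d$.
\end{proposition}

{\it Proof of Thm. \ref{rigid}.} Part a) is the first assertion of Prop. \ref{energy}. For b), let $t_i=\min(1,\bar u_i/(d-1))$. By Prop. \ref{energy} we have $\sum t_i\leq R$ for some integer $R$ with $r\leq R\leq(1+C\sqrt\varepsilon)r$. Since $\lambda$ is nonincreasing, $\sum\lambda_it_i\leq\sum_{i\leq R}\lambda_i$. So Prop. \ref{rows} gives
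$$\sum_{R<i\leq n_1}\lambda_i\leq C\varepsilon^{1/4}m^d .$$
If $n>n_1$, the boxes below row $n_1$ lie in the first $j$ columns, where $j\leq|\lambda|/n_1\leq C\sqrt\varepsilon\,m$. Let $w$ be the number of boxes in these columns. By Lemma \ref{columns} and the lower bound of Prop. \ref{energy}, applied to $K_{p'}(m')$,
$$p-(w-j)/d\geq(1-C\sqrt\varepsilon)r^d/d! .$$
Thus $w\leq C\sqrt\varepsilon\,m^d$, and in all cases $\sum_{i>R}\lambda_i\leq C\varepsilon^{1/4}m^d$.

As $\lambda$ is a weight of $\wedge^pS_d\otimes S_m$, it is the sum of $p$ distinct elements of $A$ and of a vector of size $m$. At most $\sum_{i>R}\lambda_i$ of these elements lie outside $A_R$, and the sum of the others has entries at most $\binom{R+d-1}{d-1}$. Hence all but $C\varepsilon^{1/4}m^d$ boxes of $\lambda$ lie in the rectangle with $R$ rows of length $\binom{R+d-1}{d-1}$. This rectangle contains the one in the statement, and it has at most $(1+C\sqrt\varepsilon)r^d/(d-1)!$ boxes. Since $|\lambda|\geq dp\geq(1-C\varepsilon)r^d/(d-1)!$, part b) follows on taking $\varepsilon$ small.
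\fine

It remains to prove the two propositions.

\bigskip

{\it Proof of Prop. \ref{energy}.} Let $\bar M=\E(M)$ and $\nu=\sum_{\gamma\in G}\nu_\gamma$. By (\ref{lap}) and Lemma \ref{squares},
$$0=\sigma+\Gamma\,\E(H)+\Theta-\beta\sum_{a\in A}\nu_a-\Gamma\sum_{\gamma\in G}(d-\varepsilon-|\gamma|)\nu_\gamma .$$
Using (\ref{degree}) we obtain
\begin{equation}\label{balance}
\Theta+\sigma+\varepsilon\Gamma\nu\leq\beta p+\Gamma(\bar M-m),\qquad\E(H)\leq m+d\nu .
\end{equation}
In particular $\sigma\leq Cm^{d-1}(m+\bar M)$ and $\E(H)\leq C(m+\bar M)/\varepsilon$. For $t\geq1$ and $m\geq1/\varepsilon$, Lemma \ref{moments} c) with $T=tm$ gives $\bar M\leq tm+C(m+\bar M)/t$. Choosing for $t$ a large constant, we get $\bar M\leq Cm$. Therefore $\sigma\leq Cm^d$ and $\E(H)\leq Cm/\varepsilon$.

Now take $T=m/\varepsilon$. Lemma \ref{moments} gives $\E(\chi M)\geq\bar M-C\varepsilon m$ and $\E(\chi\binom Md)\leq\sigma+\varepsilon m^d$. By Jensen's inequality $\sigma\geq\bar M^d/d!-C\varepsilon m^d$. We insert this in (\ref{balance}) and use $x^d-1-d(x-1)\geq(x-1)^2$ for $x=\bar M/m\geq0$. We find
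$$\Theta+\varepsilon\Gamma\nu+\frac{m^{d-2}(\bar M-m)^2}{d!}\leq\beta p-\frac{m^d}{d!}+C\varepsilon m^d .$$
The left side is nonnegative, which gives the lower bound on $p$. The right side is at most $C\varepsilon m^d$, which gives the bounds on $\Theta$, $\bar M$, $\nu$ and $\E(H)$.

For the last assertion take $T=m^{3/2}$. We have $M+H\leq|\lambda|\leq Cm^d$, so $\E((M+H)^2)\leq Cm^{d+1}$. Summing Lemma \ref{moments} b) over the relevant intervals $(2^kT,2^{k+1}T]$, which are at most $C\log m$, gives
$$\E(M^2\,1_{M>T})\leq C(m^dT^{2-d}+m\log m)\leq Cm^{3/2}.$$
By the Cauchy-Schwarz inequality $\E(M(M+H))\leq Cm^{5/2}+Cm^{d/2+5/4}$. This is at most $Cm^{d-1/4}$ because $d\geq3$.
\fine

{\it Proof of Prop. \ref{rows}.} Let $J=\{i\leq n_1:\bar u_i\leq d-1\}$. In this proof $\gamma$ runs over the vectors with $|\gamma|=d-1$, and $\mu=\mu_{d-1}$. Put $\psi_{i\gamma}=\sqrt{\gamma_i+1}\,\iota_{\gamma+e_i}\psi$. Then $\theta_\gamma=\sum_kx_k\psi_{k\gamma}$. Define
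$$\theta'_\gamma=\sum_{i\in J}x_i\psi_{i\gamma},\qquad W=\sum_{i\in J}\sum_\gamma\|\psi_{i\gamma}\|^2=\sum_{i\in J}\sum_{a\in A}a_i\nu_a,\qquad W'=\sum_{i\in J}\lambda_i\bar u_i .$$
Both $W$ and $W'$ are at most $Cm^d$. By Prop. \ref{energy} we have $W\geq\sum_{i\in J}\lambda_i-Cm$. So it is enough to prove that
\begin{equation}\label{goal}
(d-1)W\leq W'+C\varepsilon^{1/4}m^d .
\end{equation}

$\bullet$ {\em First we use that $\psi$ is a highest weight vector.} We claim that
\begin{equation}\label{hw}
\mathrm{Re}\sum_\gamma\langle\theta_\gamma,\theta'_\gamma\rangle\quad\mbox{and}\quad\sum_\gamma\|\theta'_\gamma\|^2\quad\mbox{are at most}\quad W+W'+Cm^{d-1/4}.
\end{equation}
Write the action of an elementary matrix as $E_{ik}=V_{ik}+X_{ik}+Y_{ik}$. Here $V_{ik}$ acts on the exterior generators indexed by $A$, the operator $X_{ik}=x_ix_k^*$ acts on $S$, and $Y_{ik}$ acts on the variables and exterior generators indexed by $G$. Each of the two sums in (\ref{hw}) has the form
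$$W+\sum_{i\in J,\ k\in J'}\E(V_{ik}X_{ki}),\qquad J'=\{1,\dots,n\}\ \mbox{ or }\ J'=J.$$
Since $E_{ik}\psi=0$ for $i<k$, the number $\E(E_{ik}X_{ki})$ equals $0$, $\lambda_i\bar u_i$ or $\bar u_i-\bar u_k$, according as $k<i$, $k=i$ or $k>i$. Moreover $\E(X_{ii}^2)\geq0$, and $\E(X_{ik}X_{ki})=\E(u_i(u_k+1))\geq\bar u_i$ for $k\neq i$. So the terms with $E_{ik}-X_{ik}$ contribute at most $W'$.

On $({\bf C}^n)^{\otimes s}\otimes({\bf C}^n)^{\otimes M}$ the operator $\sum_{i\in J,k\in J'}Y_{ik}X_{ki}$ is a sum of $sM$ transpositions composed with projections, so its norm is at most $sM$. The same bound then holds for any two polynomial representations of degrees $s$ and $M$ with $U(n)$-invariant inner products. In our case $s=H+\sum_{\alpha\in G}|\alpha|N_\alpha\leq C(M+H)$ by (\ref{degree}). Now (\ref{hw}) follows from Prop. \ref{energy}.

$\bullet$ {\em Next we use that $Q\psi=Q^*\psi=0$.} We apply (\ref{lap}) with
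$$Q'=\sum_{a\in A}g'_a\iota_a,\qquad g'_a=\sum_{i\in J,\ a_i>0}\sqrt{a_i}\,x_iy_{a-e_i}.$$
For $g\in P$ we have $[x_i^*y_\gamma^*,g]=y_\gamma^*\circ\frac{\partial g}{\partial x_i}+x_i^*\circ\frac{\partial g}{\partial y_\gamma}-\frac{\partial^2g}{\partial x_i\partial y_\gamma}$. Hence
\begin{equation}\label{second}
\sqrt\mu\,W=\sum_a\langle g_a'^*\psi,f_a^*\psi\rangle+\sum_{i\in J}\Big\langle\theta_{e_i},\sum_\gamma y_\gamma\psi_{i\gamma}\Big\rangle+\sum_\gamma\langle\sqrt\mu\,\theta_\gamma+\varphi_\gamma,\theta'_\gamma\rangle .
\end{equation}
We estimate the three sums by the Cauchy-Schwarz inequality and Prop. \ref{energy}.

Since $\sum_a\|g_a'^*\psi\|^2\leq d\,\E(MH)$, the first sum has modulus at most $Cm^{d-1/8}$.

For the second one, (\ref{lap}) applied to the differential $\sum_\gamma\sqrt{\gamma_i+1}\,y_\gamma\iota_{\gamma+e_i}$ gives $\|\sum_\gamma y_\gamma\psi_{i\gamma}\|^2\leq d\,\E(H)+\sum_aa_i\nu_a$. So its modulus is at most
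$$\Theta^{1/2}\,(d\,n_1\E(H)+dp)^{1/2}\leq C\varepsilon^{1/4}m^d .$$

For the third one we write
$$\theta_\gamma+\frac{\varphi_\gamma}{\sqrt\mu}=\frac{1-\varepsilon}{D}\,\theta_\gamma+\frac{d-1}{D}\Big(\theta_\gamma+\frac{\sqrt\mu}{\rho_{d-1}}\varphi_\gamma\Big).$$
The vectors in brackets occur in $\Theta$, and $0<(1-\varepsilon)/D\leq1/d$. So by (\ref{hw}) the real part of the third sum is at most $\sqrt\mu\,(W+W')/d+C\sqrt\varepsilon\,m^d$.

Thus (\ref{second}) gives $W\leq(W+W')/d+C\varepsilon^{1/4}m^d$, which is (\ref{goal}).
\fine

\smallskip

{\bf 2020 Mathematics Subject Classification:} 13D02, 14M25, 05E45.

{\bf Key words:} syzygies, Veronese embeddings, multigraded Betti numbers.

\end{document}
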